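\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{teo}{Theorem}[section]
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\Om}{\Omega}
\newcommand{\D}{\mathcal D}
\newcommand{\N}{\mathcal N}
\newcommand{\en}{\mathsf e}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title{The Inhomogeneity of Dense Vortex Lattices in Rotating Bose-Einstein Condensates}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study a trapped rotating Bose gas in Gross-Pitaevskii theory, in two and three dimensions, with coupling $\eps^{-2}$ and angular velocity in the whole range $|\log\eps|\ll\Om\ll\eps^{-2}$. The vortex density is then uniform to leading order. We prove the correction predicted by Sheehy and Radzihovsky, previously derived only in two dimensions and for $\Om\propto|\log\eps|$, and we sharpen it. The density is
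\[
\frac{\Om}{\pi}+\frac1{16\pi}\,\Delta_\perp\log^2\frac{\kappa\rho}{\eps^2\Om},
\]
where $\rho$ is the Thomas-Fermi profile and $\kappa$ is a universal constant. For $\Om\gg|\log\eps|^9$ the error in smooth averages of the vorticity tends to zero without any division by the number of vortices. The law remains valid down to the inter-vortex distance, up to logarithmic factors. In three dimensions we also obtain an explicit formula for the bending of the vortex lines.

The effect is in general too small to be detected by energy asymptotics. We reach it through an exact force balance and a quantitative homogenization of the stress tensor.

\medskip
MSC: 35Q55, 35Q56, 76M23.

Keywords: Bose-Einstein condensates, Gross-Pitaevskii energy, vortex lattices, vortex lines, stress tensor.
\end{abstract}

\tableofcontents

\section{Introduction}

A superfluid can imitate rigid rotation only by filling itself with quantized vortices. According to Feynman's rule, an angular velocity $\Om$ requires $\Om/\pi$ of them per unit area. The lattices seen in trapped Bose-Einstein condensates follow this rule closely, although the matter density varies strongly across the cloud. They do not follow it exactly. Sheehy and Radzihovsky \cite{SR} argued on formal grounds that a density profile $\rho$ changes the number of vortices per unit area to
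\begin{equation}\label{SR}
n\approx\frac\Om\pi+\frac1{8\pi}\log\Big(\frac1{\xi^2\Om}\Big)\,\Delta\log\rho,
\end{equation}
where $\xi$ is the size of a vortex core. This small correction has been compared successfully with measurements \cite{CHES} and simulations \cite{Dan}.

In Gross-Pitaevskii (GP) theory, \eqref{SR} has been derived in one regime. Correggi and Rougerie \cite{CR} considered two-dimensional condensates rotating at a fixed multiple of the critical speed for vortex nucleation \cite{IM}. There the two terms of \eqref{SR} have the same size, and both are determined by the leading contribution of the vortices to the energy. Experiments, however, are done far above the critical speed. In that regime only the first term has been obtained, in \cite{CY,CPRY} for two dimensions and in \cite{BJOS} for three. To our knowledge no explicit three-dimensional counterpart of \eqref{SR} has been proved at any speed. The extension to three dimensions is left open in \cite[Section 2.2]{CR}.

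There is a basic obstacle at high speed. The distortion \eqref{SR} lowers the energy only by the square of a logarithm. The fine energy expansion of Sandier and Serfaty \cite{SS12} for vortex lattices in Ginzburg-Landau theory has an error $o(1)$ \emph{per vortex}, which is vastly larger. The recent proof that the triangular lattice minimizes their renormalized energy \cite{OAI} (see also \cite{Rig}) identifies the constant in that expansion but does not reduce the error. In this paper we bypass the obstacle and establish \eqref{SR}, together with the next term, as long as the vortex cores are small compared with their spacing.

\medskip
We work in dimension $d\in\{2,3\}$, with rotation about the axis $e_3$. The subscript $\perp$ refers to the first two coordinates. In the units of \cite{CR}, the GP energy in a trap $V$ is
\begin{equation}\label{GP}
\mathcal E^{\rm GP}[\Psi]=\int_{\R^d}\Big\{\frac12|\nabla_A\Psi|^2+\frac{U|\Psi|^2+|\Psi|^4}{\eps^2}\Big\},\qquad \int_{\R^d}|\Psi|^2=1,
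\end{equation}
where
\[
\nabla_A=\nabla-iA,\qquad A=\Om\,e_3\times x,\qquad U=V-\tfrac12\eps^2\Om^2|x_\perp|^2 .
\]
We call its minimum $E^{\rm GP}$. The Thomas-Fermi (TF) density is
\[
\rho=\sigma_+,\qquad \sigma=\tfrac12(\lambda-U),
\]
with $\lambda$ fixed by $\int\rho=1$. We let $\eps\to0$ with
\begin{equation}\label{regime}
|\log\eps|\ll\Om\ll\eps^{-2},\qquad\text{and we set}\quad \ell:=|\log(\eps^2\Om)| .
\end{equation}
Thus $1\ll\ell\ll\Om$. Our result is that the vorticity of a ground state, that is, $2\pi$ times its vortex density, is
\begin{equation}\label{law}
\mu_\star=(2\Om+\Delta_\perp\Theta)\,e_3-\partial_3\nabla_\perp\Theta,\qquad \Theta=\frac18\log^2\frac{\kappa\rho}{\eps^2\Om}.
\end{equation}
For $d=2$ this means the scalar $2\Om+\Delta\Theta$. The formula has the following features.
\begin{itemize}
\item Since $\nabla\Theta=\frac\ell4\nabla\log\rho+O(1)$, it contains \eqref{SR}. The terms of order one reflect the variation of the core size with $\rho$ and, through $\kappa$, the energy of the core and of the vortex arrangement.
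\item In a two-dimensional harmonic trap with TF radius $R_{\rm TF}$ it gives
\[
n(x)=\frac\Om\pi-\frac{R_{\rm TF}^2\log\big(\kappa\rho(x)/(\eps^2\Om)\big)-|x|^2}{2\pi(R_{\rm TF}^2-|x|^2)^2}.
\]
\item In three dimensions it describes, to first order, uniformly distributed vertical lines displaced by $-\nabla_\perp\Theta/(2\Om)$. In a harmonic trap the lines bend away from the axis as they approach the surface.
\item It is accurate to a fraction of one vortex. Take for instance $d=2$ and $\Om=\eps^{-\alpha}$ with $0<\alpha<1$. The vortices $a_i$, of degrees $n_i$, then satisfy
\[
\sum_i n_i\,\phi(a_i)=\frac1{2\pi}\int\mu_\star\phi+o(1)
\]
for every smooth $\phi$ supported inside the condensate, although the sum is in general of order $\eps^{-\alpha}$.
\end{itemize}

\section{Statement of the Main Results}

The effective potential $U$ may depend on $\eps$. We assume the following, with constants independent of $\eps$.
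\begin{itemize}
\item[(H1)] $U$ is bounded in $C^d$ on compact sets, $U\ge c|x|^2-C$, and $|\nabla U|+|\nabla^2U|\le C(1+|U|)$.
\item[(H2)] $|\{0<\sigma<t\}|\le Ct$ for $t>0$.
\item[(H3)] If $d=3$, then $U$ is convex in $x_3$.
\end{itemize}
We fix $c_0>0$ and call $\D=\{\rho>c_0\}$ the bulk. Constants $C$ depend only on $c_0$ and on these assumptions. The symbol $o(1)$ stands for a quantity that tends to zero with $\eps$, uniformly in the states, balls and test functions considered. The constant in \eqref{law} is
\begin{equation}\label{kappa}
\kappa=2\exp(2\gamma/\pi+4w_\star).
\end{equation}
Here $\gamma$ is the vortex core energy of \cite{BBH} and $w_\star$ is the minimal renormalized energy of \cite{SS12}. Both are recalled in the Appendix.

A \emph{stationary state} is a normalized finite-energy solution of the Euler-Lagrange equation of \eqref{GP}. It is $C^2$ by elliptic regularity. Its current in the rotating frame and its vorticity are
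\begin{equation}\label{Jmu}
J=\operatorname{Im}(\bar\Psi\nabla_A\Psi),\qquad \mu=\curl\big(A+J/\rho\big).
\end{equation}
This $\mu$ is the gauge-invariant version of the vorticity measure of \cite{CR}, except that we do not rescale it.

\begin{teo}[\textbf{Asymptotics for the current and the vorticity}]\label{T1}\mbox{}\\
Assume \eqref{regime} and (H1)--(H3). Let $\Psi$ be a stationary state with $\mathcal E^{\rm GP}[\Psi]=E^{\rm GP}+D\,\Om\ell$ and $0\le D\le1$, for instance a ground state. Then, with
\[
\eta=\ell\,(\ell/\Om)^{1/8}+\ell\sqrt D+o(1),
\]
we have
\begin{align}
\Big|\int\big(J-\rho\,e_3\times\nabla\Theta\big)\cdot Y\Big|&\le C\eta\,\|Y\|_{C^d},\label{mainJ}\\
\Big|\int(\mu-\mu_\star)\cdot\phi\Big|&\le C\eta\,\|\phi\|_{C^{d+1}}\label{mainmu}
\end{align}
for all $Y$ and $\phi$ compactly supported in $\D$. Here $\phi$ is scalar if $d=2$ and vector-valued if $d=3$.
\end{teo}

The correction in \eqref{law} has size $\ell$. Since $\eta=o(\ell)$ whenever $D\to0$, the prediction \eqref{SR} holds throughout \eqref{regime}, even for excited states with a diverging excess energy per vortex. For ground states $\eta\to0$ as soon as $\Om\gg|\log\eps|^9$.

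For ground states the law also holds on small scales. We write $\mu_3$ for the component of $\mu$ along the axis, so that $\mu_3=\mu$ if $d=2$.

\begin{teo}[\textbf{Local law}]\label{T2}\mbox{}\\
Under the same assumptions there are $r_0,C_0>0$ with the following property. Let $\Psi$ be a ground state, $x_0\in\D$ and $(C_0\ell/\Om)^{1/2}\le r\le r_0$. Let $\phi\in C_c^3(B(x_0,r))$ satisfy $|\nabla^j\phi|\le r^{-j}$ for $j\le3$. Then
\begin{equation}\label{mainloc}
r^{2-d}\Big|\int(\mu_3-2\Om-\Delta_\perp\Theta)\,\phi\Big|\le C\eta,\qquad \eta=\ell\Big(\frac{\ell}{\Om r^2}\Big)^{1/8}+o(1).
\end{equation}
\end{teo}

So Feynman's rule holds in \emph{every} ball of the bulk with $\Om r^2\gg\ell$, and the error in \eqref{mainloc} tends to zero once $\Om r^2\gg\ell^9$.

At this precision one must check that $\mu$ still counts quantized vortices. Put $y_0=\sqrt{c_0}/8$ and call \emph{cores} the connected components of $\{|\Psi|<2y_0\}$. Let $y$ be a regular value of $\Psi$ with $|y|<y_0$. The set $\{\Psi=y\}$ lies in the cores and consists of isolated points ($d=2$) or curves ($d=3$). Let $\nu_y$ be its counting measure, respectively its tangent measure, oriented by the Jacobian of $\Psi$.

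\begin{teo}[\textbf{Quantized vortices}]\label{T3}\mbox{}\\
Assume also that $\Om=O(\eps^{-1})$. Consider the situation of Theorem \ref{T2}, or that of Theorem \ref{T1} with $r=1$ and $\|\phi\|_{C^{d+1}}\le1$.
\begin{enumerate}
\item There is a regular value $|y|<y_0$, independent of $\phi$, such that \eqref{mainloc}, respectively \eqref{mainmu}, holds with $2\pi\nu_y$ in place of $\mu$ and $\eta+\eps\Om r\sqrt\ell$ in place of $\eta$.
\item Let $d=2$ and let $\Psi$ be a ground state. Every core meeting $\D$ has diameter at most $C\eps\ell^2$. Choose a zero $a_i$ of $\Psi$ in each such core whose degree $n_i$ is not zero. Then
\[
\Big|\sum_i n_i\phi(a_i)-\frac1{2\pi}\int\mu_\star\phi\Big|\le C(\eta+\eps\Om r\ell^3).
\]
\end{enumerate}
\end{teo}

Part 1 gives \eqref{SR} for quantized vortices up to and including $\Om\propto\eps^{-1}$. This is the experimental regime, in which $\Om$ is comparable to the trap frequency.

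\begin{rem}[Admissible traps]
The assumptions hold for $V=|x|^q$ and $\Om=O(\eps^{-1})$, with $q>2$ if $d=2$ and $q>3$ if $d=3$. This includes condensates with a central hole. They also hold for anisotropic harmonic traps when $\Om$ stays below a fixed fraction of the deconfinement speed. In these cases (H2) follows from the concavity of $\sigma$ in $(|x_\perp|^2,x_3)$, respectively in $x$.

For $V=|x|^2$ and $d=2$ we have $U=\alpha|x|^2$ with $\alpha=1-\eps^2\Om^2/2$. A dilation reduces this to $U=|x|^2$, with the same $\eps$ and speed $\Om/\sqrt\alpha$. Theorems \ref{T1} and \ref{T2} therefore apply as long as $\alpha\gg\eps^2$, that is, up to the onset of the lowest Landau level regime.
\end{rem}

\begin{rem}[The value of $\kappa$]
According to the preprint \cite{OAI}, $w_\star$ is attained by the triangular lattice. The lattice formula of \cite{SS12} then gives $e^{4w_\star}=16\pi^3/(3\Gamma(1/3)^6)$. With the numerical value $\gamma\approx1.197$,
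\[
\kappa=\frac{32\pi^3e^{2\gamma/\pi}}{3\,\Gamma(1/3)^6}\approx1.92 .
\]
Our theorems, with $\kappa$ defined by \eqref{kappa}, do not rely on \cite{OAI}.
\end{rem}

\subsection{Sketch of Proofs}

In a stationary state the Coriolis force $2\Om\,e_3\times J$ is balanced by the pressure and by the divergence of the stress
\[
T_{jk}=\operatorname{Re}\big(\overline{(\nabla_A\Psi)_j}\,(\nabla_A\Psi)_k\big).
\]
The pressure is large, but a suitable multiplier eliminates it. What remains is the identity \eqref{force}, which expresses $2\Om J$ through $T$ and the potential energy density. These have size at most $\Om\ell$. The factor $\Om$ in front of $J$ is the point: knowing them up to $o(\Om)$ determines $J$ up to $o(1)$.

The stress is the derivative of the energy with respect to the metric. We therefore prove a lower bound for the energy in a variable metric and compare it with an upper bound in the Euclidean metric. If the two agree up to a relative error $\theta$, we obtain the stress up to $\sqrt\theta\,\Om\ell$.

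We thus need $\theta\ll\ell^{-2}$, whereas an expansion with error $o(1)$ per vortex gives only $\theta=o(\ell^{-1})$. For this reason we compare both bounds with the \emph{exact} energy $F$ of a homogeneous vortex lattice, without evaluating it. The comparison rests on a lemma that glues arbitrary configurations at the cost of a surface term. Only after differentiating do we insert the asymptotics of $F$. The same lemma supplies local competitors, and these give Theorem \ref{T2}.

\subsection{Discussion}

Several ingredients have precedents. The stress tensor was used to study limiting vorticities in \cite{SS03}, and its isotropy near a vortex was quantified in \cite{KS}. Fournais \cite{Fou} computed the current of an electron gas in a strong magnetic field from a commutator identity. Our scheme is closest in spirit to the transport method for linear statistics of Coulomb gases \cite{LS,Ser}, where an energy expansion with a rate controls an anisotropic first variation. Local laws by screening appear in \cite{ACO,RS}. The function $F$ is a form of the bulk energy studied in \cite{FK}. Grid constructions and the description of vortices by generic level sets are familiar from \cite{ABO}.

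The results have some limits. They concern smooth averages in the bulk, and we do not prove that the vortices form a crystal. We obtain the terms of order one in \eqref{law} only for $\Om\gg\ell^9$, while the natural threshold is probably $\Om\gg\ell^2$. For $\Om\gg\eps^{-1}$ our statements concern the current and the vorticity \eqref{Jmu}, not the positions of the zeros.

\subsection{Plan of the Paper}

Section \ref{S3} treats the homogeneous problem and Section \ref{S4} the upper bounds. Section \ref{S5} contains the lower bound and the proofs of the theorems. The Appendix deduces the asymptotics of $F$ from \cite{SS12}.

\section{The Bulk Energy}\label{S3}

Set $B=2\Om$. In \emph{magnetic units}, where lengths are measured in multiples of $B^{-1/2}$, the vector potential becomes $a=\frac12e_3\times x$. For $s\ge0$ define
\begin{align*}
e_s(u)&=\frac12|\nabla_au|^2+\frac s4(1-|u|^2)^2,\\
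F(s)&=\inf_{u\in H^1_{\rm loc}(\R^2)}\ \liminf_{L\to\infty}\frac1{4L^2}\int_{(-L,L)^2}e_s(u).
\end{align*}
By density the infimum may be taken over smooth maps. A \emph{translate} of $u$ will mean $e^{ia(y)\cdot x}u(x-y)$. Its energy density is the ordinary translate of that of $u$.

\begin{pro}[\textbf{Properties of $F$}]\label{PF}\mbox{}\\
$F$ is concave and nondecreasing, and $0\le F(s)\le s/4$. As $s\to\infty$, both one-sided derivatives satisfy $sF'_\pm(s)\to\frac14$, and
\[
F(s)=\tfrac14\log(\kappa s/2)+o(1).
\]
\end{pro}

The proof is in the Appendix. In the original units, the energy per unit volume at constant density $\rho$ is
\begin{equation}\label{g}
g(\rho)=B\rho\,F(s(\rho)),\qquad s(\rho)=\frac{2\rho}{\eps^2\Om}.
\end{equation}
Since $sF'_\pm\le F$, the function $g$ is $C\Om\ell$-Lipschitz on bounded sets.

In the rest of this section we use magnetic units and assume $e^{\ell/2}\le s\le e^{2\ell}$. A \emph{cell} is a vertex, an edge or, if $d=3$, a face of a unit cubical grid. Integrals over a cell refer to the Hausdorff measure of its dimension.

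\begin{lem}[\textbf{Gluing}]\label{Lglue}\mbox{}\\
Let $\Sigma$ be a union of closed grid cubes and let $u\in C^1(\Sigma)$. For a grid cube $K\not\subset\Sigma$, let $\beta_K$ be the sum of the integrals of $e_s(u)$ over the cells of $K$ that lie in $\Sigma$. Then $u$ has an extension in $H^1_{\rm loc}(\R^d)$ such that
\[
\int_Ke_s(u)\le C\sqrt\ell\,(\ell+\beta_K)\qquad\text{for all }K\not\subset\Sigma .
\]
The same holds if $s$ depends on the cube, provided its values on touching cubes have bounded ratio.
\end{lem}

\begin{proof}
We fill the missing cells in order of dimension. Missing vertices receive the value $1$. On a missing edge, choose the gauge in which $a$ has no tangential component, and interpolate modulus and phase linearly, with a phase increment of at most $\pi$. The energy on the edge is at most $C(1+\beta_K)$.

On a square or a cube we choose a gauge with $|a|\le C$. Since $|u|^2\le C+C(1-|u|^2)^2$, the densities $1+e_s$ with and without $a$ are comparable. We may therefore ignore $a$.

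Identify a missing square with the unit disc by a bi-Lipschitz map. Let $h$ be one plus the energy on its boundary, and put $\xi=s^{-1/2}$. We distinguish two cases, with $c$ a small constant.

If $h\ge c/\xi$, interpolate linearly in the radius between $u$ on $|x|=1$ and the constant $1$ on $|x|\le1-\xi$. This costs at most
\[
C\xi h+C\xi^{-1}\int_{|x|=1}(1+|u|^4)\le Ch .
\]

If $h<c/\xi$, then $||u|-1|\le\frac12$ on the circle. Otherwise $||u|-1|\ge\frac14$ on an arc of length $1/(Ch)$, and the potential term alone would exceed $1/(Ch\xi^2)>h$. So we can write $u=\varrho\,e^{i(n\alpha+\psi)}$, where $\alpha$ is the polar angle, $\psi$ is periodic with mean $\bar\psi$, and $n^2+\int|\psi'|^2\le Ch$. Extend $u$ as
\[
\big(1+|x|(\varrho-1)\big)\,e^{i(\bar\psi+|x|(\psi-\bar\psi))}\,v_n(x),
\]
where $v_n$ is defined as follows. Take a map $v$ of the unit disc of $\mathbb C$ with one vortex at $\frac12$, such that $v(z)=z$ on the circle, $|v|\le1$, $|v|=1$ outside $B(\frac12,\xi)$, and $\int|\nabla v|^2\le C\ell$. Put $v_0=1$, and $v_n(z)=v(z^n)$, $v_{-n}=\bar v_n$ for $n>0$. By conformal invariance $\int|\nabla v_n|^2\le C|n|\ell$. The set $\{|v_n|<1\}$ has area at most $C\xi^2$. The extension therefore costs at most
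\[
C(h+\ell\sqrt h)\le C\sqrt\ell\,(\ell+h).
\]

Finally, for $d=3$, extend to each missing cube by $0$-homogeneity about its center. In three dimensions this costs at most a constant times the energy on the faces. The last assertion holds because all these estimates survive a change of $s$ by a bounded factor.
\end{proof}

For a cube $Q$ of integer side $R$, divided into unit cubes, let $\beta(u,Q)$ be the sum of the integrals of $e_s(u)$ over all cells in $\partial Q$. There are $O(R^{d-1})$ such cells. We write $T_\perp[u]$ for the horizontal $2\times2$ block of the stress of $u$.

\begin{lem}[\textbf{Energy in a cube}]\label{Lcube}\mbox{}
\begin{enumerate}
\item Let $d=2$ and let $S$ be a constant symmetric matrix with $\det S=1$ and $\frac14\le S\le4$. For every $u\in C^1(Q)$,
\[
R^2F(s)\le\int_Q\Big\{\frac12S:T_\perp[u]+\frac s4(1-|u|^2)^2\Big\}+C\sqrt\ell\,\big(\ell R+\beta(u,Q)\big).
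\]
\item For $d=2,3$ there is $u\in C^1(Q)$ with
\[
\int_Qe_s(u)\le R^dF(s)+C\ell^{3/2}R^{d-1},\qquad\beta(u,Q)\le C\ell R^{d-1}.
\]
\end{enumerate}
\end{lem}

\begin{proof}
For part 1, place translates of $u$ on the squares $Q+(R+1)j$, $j\in\mathbb Z^2$, and fill the corridors by Lemma \ref{Lglue}. The $S$-energy in each period is bounded by the right-hand side. The substitution $x\mapsto S^{1/2}x$ preserves area and the form $a\cdot dx$, and it turns the $S$-energy into $e_s$. We obtain a competitor for $F(s)$, and part 1 follows.

For part 2, take a smooth map on $\R^2$ for which the lower limit defining $F$ is less than $F(s)+1/R$. If $d=3$, regard it as independent of $x_3$. By part 1, each of its translates $u$ satisfies
\[
\int_Qe_s(u)\ge R^dF(s)-C_1\sqrt\ell\,\big(\ell R^{d-1}+\beta(u,Q)\big).
\]
Now average over translations in a suitable large square. As $F(s)\le C\ell$, some translate satisfies
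\[
\int_Qe_s(u)+2C_1\sqrt\ell\,\beta(u,Q)\le R^dF(s)+C\ell^{3/2}R^{d-1}.
\]
The two inequalities together give both claims.
\end{proof}

\section{Energy Upper Bounds}\label{S4}

\subsection{Preliminary Steps}

For $m\ge0$ let
\[
W=m^2-2m\sigma+\sigma_+^2=(m-\rho)^2+2m\sigma_-\ge0 .
\]
Taking $m=|\Phi|^2$, we set
\[
\en(\Phi)=\tfrac12|\nabla_A\Phi|^2+\eps^{-2}W,\qquad G[\Phi]=\int\en(\Phi).
\]
On normalized functions $G$ and $\mathcal E^{\rm GP}$ differ by a constant. For $p>0$,
\begin{equation}\label{scale}
G[\sqrt p\,\Phi]=G[\Phi]+(p-1)\Lambda[\Phi]+\frac{(p-1)^2}{\eps^2}\int|\Phi|^4,
\end{equation}
where $\Lambda[\Phi]=\int\{\frac12|\nabla_A\Phi|^2+2\eps^{-2}m(m-\sigma)\}$.

To treat Theorems \ref{T1} and \ref{T2} together we use two kinds of \emph{window} $(r,\omega,\N)$.
\begin{itemize}
\item The global window is $r=1$, $\omega\equiv1$, $\N=\R^d$.
\item A local window has $x_0$ and $r$ as in Theorem \ref{T2} and $\N=B(x_0,3r)$. The weight $0\le\omega\le1$ is $r^{-1}$-Lipschitz, equals $1$ on $B(x_0,r)$ and vanishes outside $B(x_0,2r)$.
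\end{itemize}
We choose $r_0\le\frac19$ so that $\rho>c_0/2$ on $B(x_0,9r_0)$ for all $x_0\in\D$. To a window we attach
\[
\theta=\Big(\frac\ell{\Om r^2}\Big)^{1/4}+\ell^{-4},\qquad R=\lceil\sqrt\ell/\theta\rceil,\qquad\delta=RB^{-1/2}.
\]
By taking $C_0$ large we make $\theta$ as small as needed. We shall use repeatedly that
\begin{equation}\label{par}
\sqrt\ell/R\le\theta,\qquad\delta\le C\theta r,\qquad\theta^{-4}\le\Om/\ell,
\end{equation}
and that $\eps^2\le\eps^2\Om=e^{-\ell}$ is smaller than any fixed power of $\theta/\ell$.

Let $Q_y$ be the cube, or the horizontal square, of side $\delta$ centered at $y$. In magnetic units it has side $R$. For a function $h\ge0$, let $\langle h\rangle_y$ be its mean over $Q_y$, and let $[h]_y$ be the average of its means over the boundary cells of $Q_y$. Both are convolutions of $h$ with a probability measure supported in $B(0,C\delta)$. Hence
\begin{equation}\label{slide}
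\Big|\int\omega(y)\langle h\rangle_y\,dy-\int\omega h\Big|\le C\theta\int_\N h,\qquad\int\omega(y)[h]_y\,dy\le\int_\N h .
\end{equation}

\subsection{The Trial Function}

\begin{pro}[\textbf{Global upper bound}]\label{Pup}\mbox{}\\
In the global window, $\displaystyle\inf_{\|\Phi\|_2=1}G[\Phi]\le\int g(\rho)+C\theta\Om\ell$.
\end{pro}

\begin{proof}
Tile $\R^d$ by cubes of side $R+1$ in magnetic units. Let $\rho_j$ be $\theta$ plus the maximum of $\rho$ on the $j$-th tile. By \eqref{par}, neighboring values $\rho_j$ have bounded ratio. In a corner cube of side $R$ of each tile place the map of Lemma \ref{Lcube}(2) with $s=s(\rho_j)$, and fill the corridors by Lemma \ref{Lglue}. On the $j$-th tile the resulting map $u$ has mean energy at most $F(s(\rho_j))+C\theta\ell$. We return to the original units and use $\rho\le\rho_j\le\rho+C\theta$ and $\rho_j\ge\theta$. This gives
\begin{gather}
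\int\Big\{\frac\rho2|\nabla_Au|^2+\frac{\rho^2}{\eps^2}(1-|u|^2)^2\Big\}\le\int g(\rho)+C\theta\Om\ell,\label{up1}\\
\int_{\rho>0}(1-|u|^2)^2\le C\eps^2\Om\ell\,\theta^{-2}.\notag
\end{gather}

Replace $u$ by $u/\max(|u|,1-\theta)$. This multiplies $|\nabla_Au|$ by at most $(1-\theta)^{-1}$ and does not increase the potential term, so \eqref{up1} persists. Now $|u|\le1$, and
\[
|\{|u|<1\}\cap\{\rho>0\}|\le C\tau,\qquad\tau:=\eps^2\Om\ell\,\theta^{-4}.
\]

Let $\Phi=\varrho u$ with $\varrho=\min(\sqrt\rho,\rho/\sqrt\eps)$. By (H2) we have $\int|\nabla\varrho|^2\le C|\log\eps|$, and the layer $\{0<\rho<\eps\}$ contributes $O(\eps)$ to the potential energy. Moreover
\[
|\nabla_A\Phi|^2\le(1+\theta)\rho|\nabla_Au|^2+2\theta^{-1}|\nabla\varrho|^2 .
\]
Since $2|\log\eps|=\ell+\log\Om$, \eqref{par} gives $\theta^{-1}|\log\eps|\le C\theta\Om\ell$. So $G[\Phi]$ obeys the required bound.

It remains to normalize. We have $|\Phi|^2\le\rho$ and $1-C\tau\le\int|\Phi|^2\le1$. The first property implies $\Lambda[\Phi]\le G[\Phi]$. By \eqref{scale}, normalization costs at most
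\[
C\tau\Om\ell+C\tau^2\eps^{-2}\le C\tau\theta^{-4}\Om\ell\le C\theta\Om\ell.\qedhere
\]
\end{proof}

From now on $\Psi$ is as in Theorem \ref{T1} and $m=|\Psi|^2$. Proposition \ref{Pup} gives $G[\Psi]\le C\Om\ell$. The GP equation reads
\begin{equation}\label{eq}
-\tfrac12\nabla_A^2\Psi+2\eps^{-2}(m-\tilde\sigma)\Psi=0,\qquad\tilde\sigma=\sigma+\tfrac12\eps^2\Lambda[\Psi].
\end{equation}
Since $m(m-\sigma)=(m-\rho)^2+m\sigma_-+\rho(m-\rho)$, the Cauchy-Schwarz inequality gives
\begin{equation}\label{shift}
|\Lambda[\Psi]|\le C\eps^{-1}\sqrt{\Om\ell},\qquad|\tilde\sigma-\sigma|\le e^{-\ell/3}.
\end{equation}
A tilde will mark quantities built from $\tilde\sigma$ instead of $\sigma$. The functionals $\tilde G$ and $G$ differ by a constant on normalized functions. Expanding $\tilde\sigma_+^2$ to second order and using $\int m=\int\rho$, we find
\begin{equation}\label{Gtilde}
\tilde G[\Psi]\le G[\Psi]+C\eps^2\Lambda[\Psi]^2\le C\Om\ell .
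\end{equation}

\subsection{Local Comparison}

\begin{pro}[\textbf{Local upper bound}]\label{Ploc}\mbox{}\\
If $\Psi$ is a ground state, then in every local window
\[
\int_\N\tilde\en(\Psi)\le C\Om\ell r^d,\qquad\int\omega\,\tilde\en(\Psi)\le\int\omega\,g(\tilde\rho)+C\theta\Om\ell r^d .
\]
\end{pro}

\begin{proof}
\emph{Step 1 (Removing the mass constraint).} Let $y\in B(x_0,2r)$ and let $\Phi=\Psi$ outside the cube $Q_y$. We claim that
\begin{equation}\label{quasi}
Z:=\int_{Q_y}\tilde\en(\Psi)\le(1+C\theta)\int_{Q_y}\tilde\en(\Phi).
\end{equation}
We may assume $\int_{Q_y}\tilde\en(\Phi)\le Z$. Then both $m-\tilde\rho$ and $|\Phi|^2-\tilde\rho$ have norm at most $\eps\delta^{d/2}\sqrt Z$ in $L^1(Q_y)$. Put $p=\|\Phi\|_2^{-2}$. As $\tilde\Lambda[\Psi]=0$ by \eqref{eq}, we get
\[
|p-1|\le C\eps\delta^{d/2}\sqrt Z,\qquad|\tilde\Lambda[\Phi]|\le CZ+C\eps^{-1}\delta^{d/2}\sqrt Z .
\]
By \eqref{Gtilde}, $\eps\sqrt Z\le\theta$. Minimality and \eqref{scale} now give
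\[
\tilde G[\Psi]\le\tilde G[\sqrt p\,\Phi]\le\tilde G[\Phi]+C\theta Z,
\]
which proves \eqref{quasi}.

\emph{Step 2 (A competitor).} Let $s=s(\tilde\rho(y))$. On $Q_y$ the function $\tilde\rho$ is bounded below and varies by $O(\theta)$. Consequently, for any $v$, each of the densities $\tilde\en(\sqrt{\tilde\rho}\,v)$ and $B\tilde\rho(y)e_s(v)$ is at most $1+C\theta$ times the other, plus $C\theta\Om\ell$.

In magnetic units, take $v=\Psi/\sqrt{\tilde\rho}$ on the grid cubes surrounding $Q_y$. On the concentric cube of side $R-2$ take the map of Lemma \ref{Lcube}(2). Fill the layer between them by Lemma \ref{Lglue}, and insert $\Phi=\sqrt{\tilde\rho}\,v$ in \eqref{quasi}. Since $\sqrt\ell/R\le\theta$, we obtain
\[
\langle\tilde\en(\Psi)\rangle_y\le g(\tilde\rho(y))+C\theta\big(\Om\ell+[\tilde\en(\Psi)]_y\big).
\]
Integrating against $\omega$ and using \eqref{slide},
\begin{equation}\label{iter}
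\int\omega\,\tilde\en(\Psi)\le\int\omega\,g(\tilde\rho)+C\theta\Big(\Om\ell r^d+\int_{B(x_0,3r)}\tilde\en(\Psi)\Big).
\end{equation}

\emph{Step 3 (Iteration).} The argument above works for all $(C_0\ell/\Om)^{1/2}\le r\le3r_0$. Put $I(r)=r^{-d}\int_{B(x_0,r)}\tilde\en(\Psi)$. If $C_0$ is large, \eqref{iter} gives $I(r)\le C\Om\ell+\frac12I(3r)$ in this range. For $r>3r_0$ we have $I(r)\le C\Om\ell$ by \eqref{Gtilde}. Iterating gives the first claim, and \eqref{iter} then gives the second.
\end{proof}

\section{Energy Lower Bound and Asymptotics of the Vorticity}\label{S5}

\subsection{The Lower Bound in a Variable Metric}

Let $S(x)$ be a symmetric $2\times2$ matrix and $h(x)$ a scalar. Assume that both are $r^{-1}$-Lipschitz and lie between $\frac12$ and $2$. Define
\begin{align*}
\en_{S,h}(\Phi)&=\tfrac12S:T_\perp[\Phi]+\eps^{-2}hW,\\
g_{S,h}&=B\rho\sqrt{\det S}\;F\big(s(\rho)\,h/\sqrt{\det S}\big).
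\end{align*}

\begin{pro}[\textbf{Lower bound}]\label{Plow}\mbox{}\\
In any window, let $\Phi\in C^1$ satisfy $\int_\N\en(\Phi)\le C\Om\ell r^d$. Then
\[
\int\omega\,\en_{S,h}(\Phi)\ge\int\omega\,g_{S,h}-C\theta\Om\ell r^d .
\]
The same holds with $\sigma$ replaced throughout by $\tilde\sigma$.
\end{pro}

\begin{proof}
Here $Q_y$ is a horizontal square, also when $d=3$. Let $\rho_y=\min_{Q_y}\rho$. Suppose first that $\rho_y\ge\theta$, and write $\Phi=\sqrt\rho\,u$ on $Q_y$. Then $\sqrt\rho\,\nabla_Au=\nabla_A\Phi-u\nabla\sqrt\rho$, and by \eqref{par}
\[
\theta^{-1}|u\nabla\sqrt\rho|^2\le C\theta^{-2}|u|^2\le C\theta^{-2}+C\theta^{-4}W\le C\theta(\Om\ell+\en).
\]
Since $S$ and $h$ vary by $O(\theta)$ on $Q_y$, it follows that on this square
\[
\frac{\rho_y}2S(y):T_\perp[u]+\frac{h(y)\rho_y^2}{\eps^2}(1-|u|^2)^2\le\en_{S,h}+C\theta(\Om\ell+\en).
\]
In magnetic units the left-hand side is $B\rho_y\sqrt{\det S(y)}$ times the integrand of Lemma \ref{Lcube}(1), with matrix $S(y)/\sqrt{\det S(y)}$ and $s=s(\rho_y)h(y)/\sqrt{\det S(y)}$. Apply that lemma, and replace $\rho_y$ by $\rho(y)$ at a cost $C\delta\Om\ell$. We get
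\[
g_{S,h}(y)\le\langle\en_{S,h}\rangle_y+C\theta\big(\Om\ell+\langle\en\rangle_y+[\en]_y\big).
\]
If $\rho_y<\theta$ this inequality is trivial, because then $g_{S,h}(y)\le C\theta\Om\ell$. Integrate it against $\omega$ over the bounded set $\{\rho>0\}$, and use \eqref{slide} together with $0\le\en_{S,h}\le2\en$. We used only that $\rho$ is uniformly Lipschitz with bounded support, so the proof applies to $\tilde\sigma$ as well.
\end{proof}

Put $\vartheta=\theta+D$, with $D=0$ in a local window. We claim that in every window
\begin{equation}\label{sharp}
\int\omega\,\tilde\en(\Psi)\le\int\omega\,g(\tilde\rho)+C\vartheta\Om\ell r^d .
\end{equation}
In a local window this is Proposition \ref{Ploc}. In the global window, apply Proposition \ref{Plow} with $S=I$ and $h=1$ to $\sqrt p\,\Psi$, where $p=1\pm\eps\sqrt{\vartheta\Om\ell}$. Its hypothesis holds by \eqref{scale} and \eqref{shift}. Together with Proposition \ref{Pup} this gives
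\[
G[\sqrt p\,\Psi]\ge G[\Psi]-C\vartheta\Om\ell .
\]
By \eqref{scale}, used with both signs, $\eps^2\Lambda[\Psi]^2\le C\vartheta\Om\ell$. Now \eqref{sharp} follows from \eqref{Gtilde}, Proposition \ref{Pup} and \eqref{shift}.

\subsection{Evaluating the Stress Tensor}

Define
\[
f=\frac14\log\frac{\kappa\rho}{\eps^2\Om},\qquad M=\rho\,\big(f-\tfrac14\big),
\]
with $M=0$ where $\rho=0$. Where $\rho>0$ we have $\nabla M=f\nabla\rho=\rho\nabla\Theta$. By \eqref{shift}, replacing $\sigma$ by $\tilde\sigma$ changes $f\nabla\rho$ and $\nabla\Theta$ only by $o(1)$ on $\{\rho>c_0/2\}$. \emph{In the rest of this section we therefore work with $\tilde\sigma$ and drop the tildes.} The set $\D$ is kept unchanged. We also write $\eta=\ell\sqrt\vartheta+o(1)$, which agrees with the theorems up to a constant factor.

\begin{pro}[\textbf{Asymptotics for the stress}]\label{Pstress}\mbox{}\\
In any window, let the symmetric $2\times2$ matrix $S'(x)$ and the scalar $h'(x)$ be bounded by $1$ and $r^{-1}$-Lipschitz. Then
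\begin{gather}
\Big|\int\omega\,S':(T_\perp-BM\,I)\Big|+\Big|\int\omega\,h'\Big(\frac W{\eps^2}-\frac{B\rho}4\Big)\Big|\le C\eta\,\Om r^d,\label{stress}\\
\int\omega\,|\partial_3\Psi|^2\le C\vartheta\Om\ell r^d,\qquad\int\omega\,\frac W{\eps^2}\le C(1+\vartheta\ell)\,\Om r^d .\label{small}
\end{gather}
\end{pro}

\begin{proof}
Subtracting Proposition \ref{Plow} from \eqref{sharp} gives
\begin{multline}\label{diff}
\int\omega\Big\{\frac12|\partial_3\Psi|^2+\frac12(I-S):T_\perp+(1-h)\frac W{\eps^2}\Big\}\\
\le\int\omega\,\big(g(\rho)-g_{S,h}\big)+C\vartheta\Om\ell r^d .
\end{multline}
The choices $(S,h)=(I,1)$ and $(I,\frac12)$ yield \eqref{small}, because $F(s)-F(s/2)$ is bounded.

Next take $S=I+tS'$ and $h=1+th'$ with $|t|\le\frac12$. Then $\sqrt{\det S}=1+\frac t2\operatorname{tr}S'+O(t^2)$. Where $\rho\ge\ell^{-2}$, Proposition \ref{PF} gives $F(s(\rho))=f+o(1)$ and $sF'_\pm=\frac14+o(1)$, uniformly. Hence
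\[
g_{S,h}-g(\rho)=t\Big(\frac{BM}2\operatorname{tr}S'+\frac{B\rho}4h'\Big)+o(1)|t|\Om+O(t^2\Om\ell).
\]
This also holds where $\rho<\ell^{-2}$, since there the left-hand side and the main term are both $O(|t|\Om/\ell)$. Insert the expansion in \eqref{diff}, choose $t=\pm\frac14\sqrt\vartheta$ and divide by $|t|$. Taking $h'=0$ and then $S'=0$ gives \eqref{stress}.
\end{proof}

\subsection{Force Balance and Completion of the Proofs}

Call a vector field $X$ \emph{tangent} if $X\cdot\nabla\sigma=k\sigma$ for some $k\in C^1$.

\begin{lem}[\textbf{Force balance}]\mbox{}\\
Let $X\in C^1$ be tangent, with $X$ and $k$ compactly supported. Then
\begin{multline}\label{force}
-B\int J\cdot(e_3\times X)=\int\Big\{T:\nabla X-\frac12(\dv X+k)|\nabla_A\Psi|^2\\
-(\dv X+2k)\frac W{\eps^2}-\frac14\nabla k\cdot\nabla m\Big\}.
\end{multline}
\end{lem}

\begin{proof}
Multiply \eqref{eq} by the complex conjugate of $2X\cdot\nabla_A\Psi-k\Psi$, integrate and take the real part. The only nonzero commutator of covariant derivatives is $[(\nabla_A)_1,(\nabla_A)_2]=-iB$. The kinetic term therefore gives
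\[
\int\Big\{T:\nabla X-\frac12(\dv X+k)|\nabla_A\Psi|^2+B\,J\cdot(e_3\times X)-\frac14\nabla k\cdot\nabla m\Big\}.
\]
The other term gives $\eps^{-2}\int\partial_mW\,(X\cdot\nabla m-km)$. The function $W$ is $C^1$ and homogeneous of degree two in $(m,\sigma)$. Euler's identity and tangency then show that this integrand equals $X\cdot\nabla W-2kW$. One integration by parts finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorems \ref{T1} and \ref{T2}]
\emph{Step 1 (Tangent fields).} Let $X$ be tangent, with $X$ and $k$ compactly supported in $\{\omega=1\}$. Assume
\begin{equation}\label{Xb}
|X|+r|\nabla X|+r^2|\nabla^2X|+|k|+r|\nabla k|\le C .
\end{equation}
We estimate the right-hand side of \eqref{force}. By \eqref{small} and the Cauchy-Schwarz inequality, all terms containing $\partial_3\Psi$ are $O(\sqrt\vartheta\,\Om\ell r^{d-1})$. Since $|\nabla m|\le2|\Psi||\nabla_A\Psi|$, the last term is $O(\sqrt{\Om\ell}\,r^{d-1})$. To the remaining terms we apply \eqref{stress}. Dividing by $B$, we obtain
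\[
\int J\cdot(e_3\times X)=\int\Big\{M(\dv X-\dv_\perp X+k)+\frac\rho4(\dv X+2k)\Big\}+O(\eta r^{d-1}).
\]
By tangency, $\dv(\rho X)=\rho(\dv X+k)$ and $\dv(MX)=M\dv X+k(M+\rho/4)$. The second identity holds across $\{\rho=0\}$, as one sees by approximating $M$ with $C^1$ functions of $\rho$, because $\rho f\to0$ there. Both divergences integrate to zero. Therefore
\begin{equation}\label{key}
\int J\cdot(e_3\times X)=-\int M\dv_\perp X+O(\eta r^{d-1}).
\end{equation}
In the global window the error does not depend on the size of the support of $X$.

\emph{Step 2 (Horizontal current).} Let $Y$ be horizontal, supported in $\D$ or in $B(x_0,r)$, with $|\nabla^jY|\le r^{-j}$ for $j\le2$. Then $X=-e_3\times Y$ is tangent, with $k=X\cdot\nabla\sigma/\sigma$, and \eqref{Xb} holds. So \eqref{key} gives
\begin{equation}\label{hor}
\Big|\int\big(J-\rho\,e_3\times\nabla\Theta\big)\cdot Y\Big|\le C\eta r^{d-1}.
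\end{equation}
This proves \eqref{mainJ} for $d=2$. The choice $Y=r\,e_3\times\nabla\phi/\rho$, with the density used in \eqref{Jmu}, proves Theorem \ref{T2}.

\emph{Step 3 (Vertical current).} Let $d=3$ and $Y=Y_3e_3$ with $\|Y\|_{C^3}\le1$. Put $P(x)=\int_{-\infty}^{x_3}Y_3(x_\perp,z)\,dz$. We have $J\in L^1$, and $\dv J=0$ by \eqref{eq}. Hence
\[
\int J_3Y_3=-\int J\cdot\nabla_\perp P=\int J\cdot(e_3\times X_\perp),\qquad X_\perp:=e_3\times\nabla P .
\]
The field $X_\perp$ reaches the surface of the condensate. We make it tangent by adding a vertical component, which does not change $e_3\times X$.

The support of $X_\perp$ lies on vertical lines that meet $\D$. On these lines, (H3) gives $|\partial_3\sigma|\ge c>0$ wherever $|\sigma|\le c_0/2$. Choose $\chi\in C_c^\infty(-c_0/2,c_0/2)$ equal to $1$ near $0$, and set
\[
X_3=-\chi(\sigma)\frac{X_\perp\cdot\nabla\sigma}{\partial_3\sigma},\qquad k=(1-\chi(\sigma))\frac{X_\perp\cdot\nabla\sigma}{\sigma}.
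\]
Then $X=X_\perp+X_3e_3$ is tangent, and \eqref{Xb} holds by (H1). Apply \eqref{key} to $\zeta(x_3/L)X$, where $\zeta$ is a cut-off function equal to $1$ near $0$, and let $L\to\infty$. Since $\dv_\perp X=0$, we get $|\int J_3Y_3|\le C\eta$.

This completes the proof of \eqref{mainJ}. The choice $Y=\curl\phi/\rho$, or $Y=-e_3\times\nabla\phi/\rho$ if $d=2$, gives \eqref{mainmu}.
\end{proof}

\subsection{Counting the Vortices}

\begin{proof}[Proof of Theorem \ref{T3}]
\emph{Part 1.} Let $0\le\chi\le1$ be smooth, equal to $1$ on $[0,\frac32y_0]$ and to $0$ on $[2y_0,\infty)$. For a regular value $|y|<y_0$ let
\[
j_y=\nabla\arg\big(\Psi-\chi(|\Psi|)\,y\big).
\]
The function in parentheses vanishes exactly on $\{\Psi=y\}$, and it equals $\Psi-y$ nearby. Hence $\curl j_y=2\pi\nu_y$. By Sard's theorem almost every $y$ is regular.

Let $K$ be $\D$ or $B(x_0,r)$. At points of $K$ with $|\Psi|\ge2y_0$ we have $j_y=A+J/m$, so
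\[
|j_y-A-J/\rho|\le C|m-\rho||\nabla_A\Psi| .
\]
At the other points of $K$ we have $|m-\rho|\ge c_0/4$ and
\[
|j_y-A-J/\rho|\le C\,\frac{|\nabla_A\Psi|+\Om}{|\Psi-y|}.
\]
The integral of $|z-y|^{-1}$ over $|y|<y_0$ is bounded uniformly in $z$. Using \eqref{small} and $\eps\Om\le C$, we find
\begin{align*}
\int_{|y|<y_0}\|j_y-A-J/\rho\|_{L^1(K)}\,dy&\le C\int_K\big\{|m-\rho||\nabla_A\Psi|+\Om(m-\rho)^2\big\}\\
&\le Cr^d\big(\eps\Om\sqrt\ell+\ell\sqrt\vartheta\big).
\end{align*}
After enlarging $C$, the same bound holds individually for a set of $y$ filling three quarters of the disc. Test against $\curl\phi$, which is $O(1/r)$, and use \eqref{mainJ} or \eqref{hor}. This proves part 1.

\emph{Part 2.} Let $r_*=(C_0\ell/\Om)^{1/2}$, and let $x\in\D$ belong to a core of diameter $2t_0$. The core meets every circle centered at $x$ of radius $t<t_0$. If also $\eps\le t\le r_*$, the energy on that circle is at least $c/\eps$. This follows from $|\nabla|\Psi||\le|\nabla_A\Psi|$ and the one-dimensional argument used in Lemma \ref{Lglue}. On the other hand, Proposition \ref{Ploc} bounds the energy in $B(x,r_*)$ by $C\ell^2$. Since $r_*\gg\eps\ell^2$, we conclude that $t_0\le C\eps\ell^2$.

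On the boundary of a core $|\Psi|=2y_0$. Its degree $n_i$ is therefore the signed number of solutions of $\Psi=y$ in it, and it contains a zero if $n_i\ne0$. Let $K'$ be the union of the cores that meet $K$, and let $N(y)$ be the number of solutions of $\Psi=y$ in $K'$. The area formula gives
\[
\int_{|y|<y_0}N(y)\,dy\le\int_{K'}|\nabla\Psi|^2\le C\int_{K'}\big\{|\nabla_A\Psi|^2+\Om^2(m-\rho)^2\big\}\le C\Om\ell r^2 .
\]
So we can choose $y$ as in part 1 with $N(y)\le C\Om\ell r^2$. The diameter bound holds for all cores in $K'$, by the same proof with $c_0/2$ in place of $c_0$. Moving all solutions in each core to a single point of it changes $\int\phi\,\nu_y$ by at most
\[
CN(y)\,\eps\ell^2/r\le C\eps\Om r\ell^3 .
\]
This proves part 2, the sum being understood over all cores that meet the support of $\phi$.
\end{proof}

\section*{Appendix}
\addcontentsline{toc}{section}{Appendix}

We recall the constants in \eqref{kappa} and prove Proposition \ref{PF}. Let $u_0=f_0(|x|)x/|x|$ be the radial degree-one solution of $-\Delta u_0=(1-|u_0|^2)u_0$ in $\R^2$. The core energy \cite{BBH} is
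\[
\gamma=\lim_{L\to\infty}\Big(\int_{B(0,L)}\Big\{\frac12|\nabla u_0|^2+\frac14(1-|u_0|^2)^2\Big\}-\pi\log L\Big).
\]
Consider vector fields on $\R^2$ with $\dv j=0$ and $\curl j=2\pi\sum_p\delta_p-1$, where $p$ runs over a discrete set with $O(L^2)$ points in $B(0,L)$. Their renormalized energy is
\[
\mathcal W(j)=\limsup_{L\to\infty}\frac1{4L^2}\lim_{t\to0}\Big(\frac12\int_{\R^2\setminus\bigcup_pB(p,t)}\chi_L|j|^2+\pi\log t\sum_p\chi_L(p)\Big).
\]
Here $\chi_L$ is a cut-off function supported in $[-L,L]^2$, with bounded gradient, equal to $1$ at distance at least $1$ from the boundary. We set $w_\star=\inf\mathcal W$. We use two results of Sandier and Serfaty \cite{SS12}.

\begin{itemize}
\item[(A)] The infimum $w_\star$ is finite, and there is a minimizing sequence of periodic fields.
\item[(B)] Let $\mathbb D$ be the unit disc. Let $\tau\to0$ and $|\log\tau|\ll h\ll\tau^{-2}$. Then
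\begin{multline*}
\min_{u,\mathcal A}\ \frac12\int_{\mathbb D}\Big\{|\nabla_{\mathcal A}u|^2+(\curl\mathcal A-h)^2+\frac{(1-|u|^2)^2}{2\tau^2}\Big\}\\
=\mathcal I+\Big(\frac\gamma{2\pi}+w_\star\Big)h|\mathbb D|+o(h),
\end{multline*}
where the mean-field energy is
\[
\mathcal I=\min_{H-h\in H^1_0(\mathbb D)}\Big\{\frac12|\log(\tau\sqrt h)|\int_{\mathbb D}|-\Delta H+H|+\frac12\|H-h\|_{H^1}^2\Big\}.
\]
\end{itemize}
Statement (B) is their expansion of the minimal Ginzburg-Landau energy in the case $h\gg|\log\tau|$, where the number of vortices is $(1+o(1))h|\mathbb D|/2\pi$.

\begin{proof}[Proof of Proposition \ref{PF}]
Lower limits and infima of nondecreasing affine functions of $s$ are nondecreasing and concave. The competitor $u=0$ gives $F\le s/4$.

For the lower bound take $h=s$ and $\tau=1/s$ in (B). With $\mathcal A=ha$ the functional becomes the integral of $e_s$ over $\sqrt h\,\mathbb D$. Averaging over translates of a near-optimal map shows that the minimum is at most $h|\mathbb D|F(s)$. Next let $\zeta=\min(1,\sqrt h\,(1-|x|))$. Then
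\[
\int|-\Delta H+H|\ge h\int\zeta+\langle\zeta,H-h\rangle_{H^1},\qquad\|\zeta\|_{H^1}^2\le C\sqrt h .
\]
Completing the square gives $\mathcal I\ge\frac14h|\mathbb D|\log s-C\sqrt h\log^2s$. Hence
\[
F(s)\ge\frac14\log s+\frac\gamma{2\pi}+w_\star-o(1).
\]

For the upper bound take a periodic field $j$ from (A). The field $j+a$ has curl $2\pi\sum_p\delta_p$, so it is the gradient of a phase $\varphi$ defined modulo $2\pi$. Fix a small $t>0$. Let $u=e^{i\varphi}$ outside the discs $B(p,t)$, and
\[
u=e^{i\varphi}\,\frac{f_0(\sqrt s\,|x-p|)}{f_0(\sqrt s\,t)}\qquad\text{in }B(p,t).
\]
Near $p$, the field $j$ is $e_3\times(x-p)/|x-p|^2$ plus a smooth field. So as $s\to\infty$ each disc contributes $\pi\log(t\sqrt s)+\gamma+O(t)+o(1)$. There is one disc per area $2\pi$, and $e_s(u)=\frac12|j|^2$ outside the discs. Letting $s\to\infty$ and then $t\to0$ gives
\[
\limsup_{s\to\infty}\Big(F(s)-\frac14\log s\Big)\le\frac\gamma{2\pi}+\mathcal W(j).
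\]
By (A) and \eqref{kappa}, the expansion of $F$ follows.

Finally, concavity gives for every $q>1$
\[
\frac{F(qs)-F(s)}{q-1}\le sF'_\pm(s)\le\frac{F(s)-F(s/q)}{1-1/q}.
\]
Letting $s\to\infty$ and then $q\to1$ shows that $sF'_\pm(s)\to\frac14$.
\end{proof}

\end{document}
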